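\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\ii{\mathrm i}
\newcommand\zb{{\bar z}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cD{\mathcal D}
\newcommand\cT{\mathcal T}
\newcommand\cG{\mathcal G}
\newcommand\cK{\mathcal K}
\newcommand\fg{\mathfrak g}
\newcommand\fk{\mathfrak k}

\begin{document}

\begin{center}
{\bf\Large Runge's theorem for minimal and constant mean curvature surfaces in homogeneous three-manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
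{\bf Abstract.}
We prove a Runge approximation theorem, with interpolation, for conformal minimal immersions into every simply connected three-dimensional unimodular Lie group with any left invariant metric. We prove the same for conformal immersions of any nonzero constant mean curvature into every space $\mathbb E(\kappa,\tau)$. The approximating immersions are complete. Thus every open Riemann surface is a complete minimal surface in $\mathrm{Sol}_3$, in $\widetilde{\mathrm{SL}}_2(\R)$, and in every homogeneous $3$-sphere, and a complete surface of any constant mean curvature $H\ne0$ in $\mathbb H^2\times\R$.

\noindent{\bf Keywords.} Riemann surface, minimal surface, constant mean curvature, homogeneous three-manifold, Runge approximation.

\noindent{\bf Mathematics Subject Classification (2020).} 53A10, 53C42, 53C30, 30E10.
\end{quote}

\section{Introduction}

A conformal immersion $f:M\to X$ of a Riemann surface into an oriented Riemannian $3$-manifold is an \emph{$H$-immersion} if it has constant mean curvature $H\in\R$, that is, if
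\[
\nabla_\zb f_z=\ii H\,f_\zb\times f_z
\]
in every local holomorphic coordinate $z$. For $H=0$ these are the conformal minimal immersions.

Minimal surfaces in $\R^3$, and surfaces with $H=1$ in $\mathbb H^3$ \cite{Br}, are locally projections of holomorphic null curves in $\C^3$ and $\mathrm{SL}_2(\C)$. This brings them within reach of Oka theory. Runge's theorem for minimal surfaces in $\R^3$ is due to Alarc\'on and L\'opez \cite{AL}, and interpolation was added by Alarc\'on and Castro-Infantes \cite{AC}; see \cite{AFL}. Alarc\'on and Hidalgo \cite{AH} built the corresponding theory in $\mathrm{SL}_2(\C)$, and obtained a Runge theorem for Bryant surfaces on simply connected sets. Superminimal surfaces in $\mathbb S^4$ are treated in \cite{AFLa}. Each of these results rests on a representation by holomorphic curves in a finite dimensional complex manifold.

We prove Runge's theorem for the following pairs $(X,H)$, for most of which no such representation is known.
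\begin{itemize}
\item[(A)] $X$ is a simply connected $3$-dimensional unimodular Lie group with an arbitrary left invariant metric, and $H=0$. The groups are $\R^3$, $\mathrm{Nil}_3$, $\mathrm{Sol}_3$, $\widetilde{\mathrm E}(2)$, $\widetilde{\mathrm{SL}}_2(\R)$, and $\mathrm{SU}_2$.
\item[(B)] $X=\mathbb E(\kappa,\tau)$ with $\kappa\ne4\tau^2$, and $H\neq0$ is arbitrary. These are the simply connected homogeneous $3$-manifolds with $4$-dimensional isometry group: $\mathbb H^2\times\R$, $\mathbb S^2\times\R$, $\mathrm{Nil}_3$, $\widetilde{\mathrm{SL}}_2(\R)$, and the Berger spheres.
\end{itemize}

\begin{theorem}\label{th:main}
Let $(X,H)$ be as in {\rm(A)} or {\rm(B)}. Let $M$ be an open Riemann surface, $K\subset M$ a Runge compact set, and $\Lambda\subset M$ a closed discrete set. Let $f:K\cup\Lambda\to X$ be a map whose restriction to $K$ extends to an $H$-immersion of a neighborhood of $K$. Then for every $\varepsilon>0$ there is a complete $H$-immersion $\tilde f:M\to X$ such that $\operatorname{dist}(\tilde f,f)<\varepsilon$ on $K$ and $\tilde f=f$ on $\Lambda$.
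\end{theorem}

The set $K$ need not be connected or simply connected. The flat case of the theorem is known \cite{AL,AC}; we have not found the other cases in the literature. Taking $K=\varnothing$ and $f(\Lambda)$ dense gives two existence results.

\begin{corollary}
Every open Riemann surface admits a complete conformal minimal immersion with dense image into every connected $3$-dimensional unimodular Lie group with a left invariant metric.
\end{corollary}

\begin{corollary}
For every $H\neq0$, every open Riemann surface admits a complete $H$-immersion with dense image into every space $\mathbb E(\kappa,\tau)$, $\kappa\ne4\tau^2$.
\end{corollary}

In particular, the sign of $4H^2+\kappa$, which governs much of the geometry of these surfaces, places no restriction on their conformal type. Unimodularity cannot be dropped from (A). Indeed, $\mathbb H^3$ is a metric Lie group whose minimal surfaces have curvature at most $-1$, so by Ahlfors' lemma none is conformal to $\C$. We make no claim about properness, or about $H=0$ in the two product spaces.

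Both cases reduce to one cubic Cauchy--Riemann system for a spinor, with three real constants $c_1,c_2,c_3$. This reduction combines the spinor representation of Berdinsky and Taimanov \cite{BT} with Daniel's sister correspondence \cite{Da}. The main problem is to extend a solution, approximately, across an annulus of arbitrary modulus. We solve it in three ways.
\begin{itemize}
\item If some $c_j$ vanishes, we apply a L\'opez--Ros transformation \cite{LR} with a rapidly oscillating holomorphic parameter. Outside the given domain the system averages to a linear one.
\item If the $c_j$ have different signs, we first make the surface vertical along its boundary. We then attach a surface whose Gauss map runs very fast along a stable closed geodesic. Here we use the known fact that the left invariant Gauss map is harmonic for a singular metric; see \cite{IL,MP}.
\item If the $c_j$ have equal signs, we use Cherednik's elliptic Lax pair \cite{Ch}. We prove a global Iwasawa decomposition for it and work with holomorphic potentials, following Dorfmeister, Pedit, and Wu \cite{DPW}.
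\end{itemize}
Periods are controlled by domination, as in \cite{AF1}. Completeness comes from a nonlinear boundary layer, modelled on the Riemann--Hilbert deformations of \cite{AF2}.

\subsubsection*{Organization of the paper}
Section \ref{s:prel} sets up the spinor equation and states four key lemmas, from which Section \ref{s:main} deduces Theorem \ref{th:main}. The first three are proved in Sections \ref{s:pert} and \ref{s:layer}. Sections \ref{s:solv} to \ref{s:comp} prove the three cases of the fourth.

\section{Preliminaries and key lemmas}\label{s:prel}

A \emph{domain} is a smoothly bounded compact subset of $M$, not necessarily connected. For domains we write $K\prec L$ if $K\subset\mathring L$ and $L\setminus\mathring K$ is a union of annuli joining $bK$ to $bL$. The dot and cross products on $\C^3$ are complex bilinear.

\subsection{The spinor equation}
Let $m=\operatorname{diag}(m_1,m_2,m_3)$ be real. Put $c_i=m_j+m_k$ for $\{i,j,k\}=\{1,2,3\}$, and $b=c_1-c_2$. Consider the equations
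\begin{equation}\label{eq:A}
A_\zb+(m\bar A)\times A=0,\qquad A\cdot A=0,
\end{equation}
for a $\C^3$-valued form $A\,dz$. Write $A=(p^2-q^2,\ \ii(p^2+q^2),\ 2pq)$ and $s=(p,q)$. Where $s\ne0$, \eqref{eq:A} is equivalent to
\begin{equation}\label{eq:S}
s_\zb=\cN(s):=\frac\ii2\Big(b\bar p^2q+(c_3|q|^2+2m_3|p|^2)\bar q,\ \ -b\bar q^2p-(c_3|p|^2+2m_3|q|^2)\bar p\Big).
\end{equation}
This equation is independent of the coordinate if $s\sqrt{dz}$ is kept invariant. Unless stated otherwise, $z$ is a fixed holomorphic immersion $M\to\C$ (Gunning--Narasimhan). Continuous weak solutions are real analytic.

\emph{Case} (A). By \cite{Mi} there is a left invariant orthonormal frame with $\nabla_{E_i}E_j=m_iE_i\times E_j$. The imaginary part of the first equation in \eqref{eq:A} is the Maurer--Cartan equation for
\[
\ell(s)=2\re(A\,dz).
\]
Its real part says that a map $f$ with $f^{-1}df=\ell(s)$ is harmonic. We set $I=X$ and $T=\{\pm1\}$.

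\emph{Case} (B). Let $I$ be the bundle of positive orthonormal frames whose third vector is the vertical Killing field. It is identified with the identity component of the isometry group. It has a left invariant coframe $(\vartheta^1,\vartheta^2,\vartheta^3,\omega)$ such that $\vartheta$ is the tautological form,
\[
\nabla=d+(\tau\vartheta+\omega e_3)\times{},\qquad d\omega=-(\kappa-4\tau^2)\,\vartheta^1\wedge\vartheta^2;
\]
cf.\ \cite{Da}. Write $\tau+\ii H=\tau_1e^{\ii\psi_0}$ with $\tau_1>0$, and put
\[
k_0=\frac{\kappa-4\tau^2}{2\tau_1},\quad m=\operatorname{diag}(\tau_1,\tau_1,\tau_1+k_0),\quad\text{so that}\quad c_1=c_2=\frac{4H^2+\kappa}{2\tau_1},\quad c_3=2\tau_1.
\]
For a framed conformal immersion write $\vartheta=2\re(e^{-\ii\psi_0}A\,dz)$. The first structure equation and the mean curvature equation together read
\[
A_\zb+(\tau_1\bar A+\omega(\partial_\zb)e_3)\times A=0.
\]
The third component gives $d\,2\re(A_3dz)=-2\tau_1\vartheta^1\wedge\vartheta^2$. Hence the equation for $d\omega$ says that $\beta=\omega-2k_0\re(A_3dz)$ is closed. Rotating the frame locally, we make $\beta=0$, which leaves only constant rotations. Thus $H$-immersions are locally the projections of maps $F$ into $I$ with
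\[
F^{-1}dF=\ell(s):=\big(2\re(e^{-\ii\psi_0}A\,dz),\ 2k_0\re(A_3\,dz)\big),
\]
where $s\ne0$ solves \eqref{eq:S}. Constant rotations act on $s$ by the group $T=\{\operatorname{diag}(e^{\ii t},e^{-\ii t})\}$, which preserves \eqref{eq:S} since $b=0$.

In both cases the spinor $s$ of an $H$-immersion is a section of a flat bundle with structure group $T$, which we call the \emph{twist}. If $s$ is allowed to vanish, we speak of an \emph{$H$-map}. The induced metric is $4|s|^4|dz|^2$.

\subsection{Periods}
Let $K$ be a domain and $\Lambda\subset\mathring K$ a finite set. A \emph{spine} is a finite graph $\Gamma\subset\mathring K$ with smooth edges which is a deformation retract of $K$ and has $\Lambda$ among its vertices. Fix a twist, and a flat trivialization over each of the $n$ edges. Integrating $\ell(s)$ along the edges defines a smooth \emph{period map} $s\mapsto\cP(s)\in I^n$ on continuous sections over $\Gamma$.

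Let $s$ be the spinor of an $H$-map $f$, and let $s'$ solve \eqref{eq:S} on a domain retracting to $\Gamma$, with the same twist and periods. Then $s'$ is the spinor of a single valued $H$-map which agrees with $f$ at all vertices. Indeed, the two frames can be chosen to agree at all vertices of the universal cover.

A point is \emph{good} if $s\ne0$ there in case (A), and if $|p|\ne|q|$ there in case (B). At a good point, $s\mapsto\ell(s)(v)$ is a submersion for every tangent vector $v\ne0$. To see this, note that the variations of $A$ fill $\C A\oplus\C\nu$, where $\nu$ is the unit normal. They give all variations of $\vartheta(v)$. In case (B), those which fix $\vartheta(v)$ change $\omega(v)$ by arbitrary multiples of $k_0\nu_3\sin\psi_0$, and $|\nu_3|=\big||p|^2-|q|^2\big|/|s|^2\neq0$. Therefore $\cP$ is a submersion at $s$ whenever each edge contains a good point.

An $H$-map is \emph{nondegenerate} if each component of its domain contains a good point. Good points are then dense, and we always choose spines with a good point on each edge.

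\subsection{Key lemmas}
In the following statements $K$ is a domain. Approximation means smooth approximation on $K$, with equality on any given finite set $\Lambda\subset\mathring K$.

\begin{lemma}[General position]\label{l:gp}
Let $f$ be an $H$-immersion, or a nondegenerate $H$-map, near $K$. Then $f$ can be approximated by nondegenerate $H$-immersions near $K$ for which $0$ is a regular value of $|p|^2-|q|^2$.
\end{lemma}

\begin{lemma}[Arcs]\label{l:arcs}
Let $S$ be the union of $K$ and finitely many disjoint smooth arcs, each meeting $K$ transversely and exactly at one or both of its endpoints. Every nondegenerate $H$-immersion near $K$ can be approximated by nondegenerate $H$-immersions near $S$.
\end{lemma}

\begin{lemma}[Boundary layer]\label{l:layer}
There is $d_0=d_0(X,H)>0$ with the following property. If $K\prec L$, then every nondegenerate $H$-map near $L$ can be approximated by $H$-maps defined near domains $L'$, with $K\prec L'\prec L$, such that
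\begin{enumerate}
\item[(i)] every path from $K$ to $bL'$ has length greater than $d_0$, and
\item[(ii)] $|p|>|q|$ on $bL'$.
\end{enumerate}
The same holds with $|p|<|q|$ in {\rm(ii)}.
\end{lemma}

\begin{lemma}[Extension]\label{l:ext}
If $K\prec L$ are connected, then every nondegenerate $H$-immersion near $K$ can be approximated by $H$-maps defined on $L$.
\end{lemma}

\section{Approximation by complete $H$-immersions}\label{s:main}

\begin{proof}[Proof of Theorem \ref{th:main} assuming Lemmas \ref{l:gp}--\ref{l:ext}]
There is a nondegenerate $H$-immersed disc through each point of $X$; see \eqref{eq:model}. So we may assume $K\ne\varnothing$.

Choose a Runge domain $K_0$ with $K\subset\mathring K_0$ and $\Lambda\cap K_0=\Lambda\cap K$, near which $f$ is an $H$-immersion. Approximate $f$ there by a nondegenerate $f_0$, using Lemma \ref{l:gp}. Exhaust $M$ by Runge domains $K_0\Subset K_1\Subset\cdots$, connected for $n\ge1$, whose boundaries avoid $\Lambda$. We construct nondegenerate $H$-immersions $f_n$ near $K_n$ such that:
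\begin{itemize}
\item[(a$_n$)] $f_n$ is as close as desired to $f_{n-1}$ on $K_{n-1}$;
\item[(b$_n$)] $f_n=f$ on $\Lambda\cap K_n$;
\item[(c$_n$)] every path from $K_{n-1}$ to $bK_n$ has $f_n$-length greater than $d_0$.
\end{itemize}

Add to $K_{n-1}$ small discs around the points of $\Lambda\cap K_n\setminus K_{n-1}$. Define $f_{n-1}$ on them as a nondegenerate $H$-immersion with the required values. Since the resulting set is Runge, we can attach disjoint arcs to it so that $K_n$ is a regular neighborhood of the union.

Lemma \ref{l:arcs} gives an $H$-immersion near a domain $L\prec K_n$ which contains this union in its interior. Lemma \ref{l:layer} then gives (c$_n$), already for paths reaching the boundary of some $L'\prec L$. We apply Lemma \ref{l:gp} on $L'$, Lemma \ref{l:ext} to extend beyond $K_n$, and Lemma \ref{l:gp} on $K_n$. This produces $f_n$.

If the approximations are close enough, the $f_n$ converge to an $H$-immersion $\tilde f$ which approximates and interpolates $f$, and which satisfies every (c$_n$) with $d_0/2$ in place of $d_0$. Hence $\tilde f$ is complete.
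\end{proof}

\section{Proofs of Lemmas \ref{l:gp} and \ref{l:arcs}}\label{s:pert}

Let $L$ be a domain with a twist. On some of its boundary curves, possibly none, prescribe a smooth totally real subbundle of rank $2$. The other curves are called \emph{free}, and we assume that each component of $L$ has one. Boundary conditions will be used only in Section \ref{s:sl}.

Let $\mathcal W$ be the space of $W^{1,8}$ sections with boundary values in the prescribed subbundles. It embeds compactly in the H\"older space $C^{2/3}$. A compact set $S\subset L$ is \emph{accessible} if every component of $L\setminus S$ meets a free curve. The next lemma is a form of the Lax--Malgrange duality argument.

\begin{lemma}\label{l:lin}
Let $\cD=\partial_\zb-\mathsf a$, where $\mathsf a$ is bounded, measurable, and real linear. Then $\cD:\mathcal W\to L^8$ has a bounded right inverse. If $S$ is accessible, $h\in L^8$, and $v\in\mathcal W$ satisfies $\cD v=h$ almost everywhere on $S$, then $v$ is a uniform limit on $S$ of sections $v'\in\mathcal W$ with $\cD v'=h$ on $L$.
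\end{lemma}

\begin{proof}
With totally real conditions added on the free curves, $\cD$ is Fredholm \cite[App.\ C]{MS}. So it suffices for the first claim to show that its range on $\mathcal W$ is dense.

Suppose that $\phi\in L^{8/7}$ annihilates $\cD w$ for all $w\in\mathcal W$ supported off $S$. Extended by zero across the free curves, $\phi$ solves the adjoint equation off $S$. By elliptic regularity and unique continuation \cite[Sec.\ 2]{FHS}, $\phi=0$ on $L\setminus S$. Taking $S=\varnothing$ proves the first claim.

Let $\mu$ be a measure on $S$ annihilating $\ker\cD$. Then $\mu(w)=\int\langle\cD w,\phi\rangle$ for some $\phi\in L^{8/7}$, and $\phi$ vanishes off $S$. If $\cD v_0=h$, it follows that $\mu(v-v_0)=0$. The Hahn--Banach theorem gives the second claim.
\end{proof}

\begin{lemma}\label{l:pert}
Let $s_0\in\mathcal W$ solve $s_\zb=\mathcal F(z,s)$, where $\mathcal F$ is defined near the graph of $s_0$, is measurable in $z$, and is smooth in $s$ with bounds uniform in $z$. Let $\Gamma$ be an accessible graph with a good point of $s_0$ on each edge.
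\begin{enumerate}
\item[(i)] The derivative at $s_0$ of $s\mapsto(s_\zb-\mathcal F(z,s),\cP(s))\in L^8\times I^n$ has a bounded right inverse.
\item[(ii)] Let $e_N$ be uniformly bounded continuous maps from a $C^{2/3}$ ball around $s_0$ into $L^\infty$. Assume that $e_N(s_N)\to0$ weakly for every sequence $s_N$ in the ball. Then for large $N$ the equations
\[
s_\zb=\mathcal F(z,s)+e_N(s),\qquad\cP(s)=\cP(s_0)
\]
have solutions in $\mathcal W$ which converge to $s_0$ in $C^{2/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivative has the form $(\cD,d\cP)$. Since $\Gamma$ has measure zero, Lemma \ref{l:lin} shows that $\ker\cD$ is dense in $C^0(\Gamma)$. So $d\cP$ is onto on $\ker\cD$, which proves (i).

Let $\mathcal R$ be the right inverse, and let $Q$ be the quadratic remainder in a chart of $I^n$. For (ii) it suffices to solve
\[
v=\mathcal R\big((e_N(s_0+v),0)-Q(v)\big).
\]
The operator $\mathcal R$ is compact into $C^{2/3}$. Hence $\mathcal R(e_N(s_0+v),0)\to0$ uniformly in $v$. So the right side maps any sufficiently small $C^{2/3}$ ball into itself when $N$ is large, and Schauder's theorem applies.
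\end{proof}

\begin{proof}[Proof of Lemma \ref{l:gp}]
Work on a slightly larger domain, with spine $\Gamma$, and assume first that $f$ is nondegenerate. By Lemma \ref{l:pert}(i), the nearby solutions with the same periods form a Banach manifold.

Evaluation at any interior point $z$ is a submersion on this manifold. Indeed, take a bounded section with a given value at $z$ and very small support. Approximate it on $\Gamma\cup\{z\}$ by an element of $\ker\cD$, and correct the small value of $d\cP$.

By compactness, a finite dimensional family of solutions has submersive evaluation at all points of $K$. By Sard's theorem, a generic member avoids $0\in\C^2$ and is transverse to $\{|p|=|q|\}$.

It remains to treat a degenerate immersion in case (B). Allow the closed form $\beta$ of Section \ref{s:prel} to be nonzero. This adds $\frac\ii2\beta(\partial_\zb)(p,-q)$ to $\cN(s)$, and adds $\beta$ to the last component of $\ell(s)$. There are closed forms whose restrictions to $\Gamma$ are bumps at any chosen interior point of an edge. These supply the $\omega$-direction of each period, while variations of $s$ supply the $\vartheta$-directions. With $\beta$ in a finite dimensional space as a further unknown, the preceding argument applies.
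\end{proof}

\begin{proof}[Proof of Lemma \ref{l:arcs}]
Extend $s$ smoothly and without zeros over the arcs with a free endpoint.

For each other arc, choose branches of the spinor and the frame at both ends. The values $\ell(s)(v)$ with $s\ne0$ form a symmetric cone which spans the Lie algebra of the connected group $I$. So every element of $I$ is the period of a piecewise constant nonvanishing $s$ on the middle of the arc. Smooth such an $s$, and correct the small error near a good point placed on an initial subarc. We obtain a nonvanishing extension whose period joins the two frames. It also determines the extended twist.

Let $s_0$ be a smooth extension to a regular neighborhood of $S$, and enlarge the spine of $K$ to a spine of this neighborhood contained in $S$. Let $U_N$ be regular neighborhoods shrinking to $S$. Apply Lemma \ref{l:pert}(ii) with $\mathcal F=\cN(s)$ on $K$, with $\mathcal F=\partial_\zb s_0$ elsewhere, and with
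\[
e_N(s)=\mathbf 1_{U_N\setminus K}\,(\cN(s)-\partial_\zb s_0).
\]
The resulting spinors solve \eqref{eq:S} on $U_N$ and have the right periods.
\end{proof}

\section{Proof of Lemma \ref{l:layer}}\label{s:layer}

In this section constants $C$ depend only on $m$. Let $\cT$ be the Cauchy transform of the unit disc. For small $\delta>0$, contraction in $C^{2/3}$ gives a unique small solution of
\begin{equation}\label{eq:model}
\sigma^*=(\delta,0)+\cT\cN(\sigma^*),\qquad\sigma^*=(\delta,0)+O(\delta^3).
\end{equation}
It solves \eqref{eq:S}. If $b=0$, uniqueness gives $\sigma^*(e^{\ii t}\zeta)=\operatorname{diag}(1,e^{-\ii t})\sigma^*(\zeta)$.

Near each curve of $bL$ take a conformal coordinate $z=x+\ii y$, with $-a\le x\le0$ and $y\in\R/2\pi\Z$, in which the curve is $\{x=0\}$. The twist around it is $\operatorname{diag}(e^{\ii\pi N_0},e^{-\ii\pi N_0})$, with $N_0\in\Z$ in case (A). For positive $N\in N_0+2\Z$,
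\[
\sigma=\sqrt N\,e^{Nz/2}\,\sigma^*(e^{Nz})
\]
is an exact solution with this twist.

Let $\|u\|_x$ be the sum of the moduli of the Fourier coefficients of $u(x+\ii\,\cdot)$. The frequencies need not be integers. This norm is submultiplicative, and by Bernstein's theorem it is dominated by the $C^{2/3}$ norm. Thus $\|\sigma\|_x\le C\delta\sqrt Ne^{Nx/2}$. Also $\|w\|_x\le C_0$ for all $w$ in a $C^{2/3}$ ball around the given spinor $s$, with $C_0$ depending on $s$.

For such $w$ we solve
\begin{equation}\label{eq:r}
r_\zb=h:=\cN(\sigma+w+r)-\cN(\sigma)-\cN(w).
\end{equation}
In the mode $e^{\ii ky}$ this reads $r_k'-kr_k=2h_k$. We integrate from $x=-a$ if $k\le N/4$, and from $x=0$ otherwise. This gives
\[
\|r\|_*:=\sup_xe^{-Nx/4}\|r\|_x\le2\int_{-a}^0e^{-Nx/4}\|h\|_x\,dx .
\]
Each monomial in $h$ contains a factor from $\{\sigma,r\}$ and a factor from $\{w,r\}$, possibly the same factor $r$. So for $\|r\|_*\le C_0$ the right side is at most
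\[
C\big(\delta^2C_0+C_0^2N^{-1/2}+C_0^3a\big),
\]
and the Lipschitz constant in $r$ is at most $C(\delta^2+C_0^2a)$. Fix $\delta$ small, \emph{depending only on $m$}. Then take $a$ small and $N$ large. Contraction gives a solution $r=r(w)$ of \eqref{eq:r}, continuous in $w$, with $\|r\|_*\le C_0$.

Let $\chi(x)$ vanish near $-a$ and equal $1$ for $x\ge-a/2$. Put $s'=w+\chi(\sigma+r(w))$. Then
\[
s'_\zb-\cN(s')=w_\zb-\cN(w)-e_N(w),
\]
where $e_N(w)$ is supported in $\{-a\le x\le-a/2\}$ and is exponentially small. Lemma \ref{l:pert}(ii) provides $w\to s$ for which $s'$ is a solution with the periods of $s$.

On $\{-1/N\le x\le0\}$ we have $s'=\sigma+O(1)$. So for large $N$ we have $|p|>|q|$ and $|s'|\ge\delta\sqrt N/4$ there. Let $L'$ be bounded by $\{x=-1/(2N)\}$, and take $d_0=\delta^2/20$. For the opposite inequality use $(0,\delta)$ in \eqref{eq:model} and $N\in-N_0+2\Z$. \qed

\section{Proof of Lemma \ref{l:ext} when $c_1c_2c_3=0$}\label{s:solv}

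\subsection{The configuration}\label{ss:conf}
The following sets are used here and in Section \ref{s:sl}. Choose $L^+\succ L$. To each curve of $bK$ attach an arc which crosses $L\setminus K$ once and ends in $\mathring L^+\setminus L$. Let $S$ be the union of $K$ and these arcs. The components of $L\setminus S$ are simply connected.

By Lemma \ref{l:arcs} we may assume that $f$ is defined near a regular neighborhood $K^+\prec L^+$ of $S$ with real analytic boundary. Each annulus of $L^+\setminus\mathring K^+$ has a conformal coordinate $z=x+\ii y$, with $0\le x\le x_1$ and $y\in\R/2\pi\Z$, in which $bK^+=\{x=0\}$. By reflection the coordinate extends to
\[
Z=\{-a\le x\le x_1\},
\]
where $a>0$ is so small that $Z\cap S=\varnothing$. Put $Z_-=Z\cap\{x\le0\}$. All annuli are treated simultaneously, and we write as if there were one. Periods refer to a spine $\Gamma$ of $K$.

\subsection{The averaged equation}
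The twist is trivial on $\Omega=Z\cap L$, since $\Omega\subset L\setminus S$. Fix a branch there. A cyclic permutation of the axes acts on $s$ by a constant unitary matrix, so on $\Omega$ we may assume $c_3=0$ in \eqref{eq:S}.

Then $|p_\zb|\le C|p|$, so $p$ has isolated zeros unless it vanishes identically. In the latter case we interchange $p$ and $q$ by a half turn about $e_1$. We may therefore choose $K^+$ and $a$ so that the components of $\Omega$ and of $\Omega\cap Z_-$ are discs, and $p\ne0$ on $\Omega\cap Z_-$. Extend the spinor from $K^+\cap L$ to a smooth section $s_0=(p_0,q_0)$ on $L$, with $p_0\ne0$ on $\Omega$.

The \emph{averaged equation} on $L$ is \eqref{eq:S} with $b$ replaced by $0$ on $\{x>0\}$. There, and where $p\neq0$, it is linear in suitable variables:
\begin{equation}\label{eq:av}
(pq)_\zb=0,\qquad(\log p)_\zb=\ii m_3\,\overline{pq}.
\end{equation}

We first solve the averaged equation on $L$. On $\Omega$ define $\Theta(z,v)=(p,q)$ by
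\[
p=p_0e^{v_1/p_0},\qquad pq=p_0q_0+q_0v_1+p_0v_2 .
\]
Then $\Theta=s_0+v+O(|v|^2)$. With $\chi$ as in Section \ref{s:layer}, substitute $s=s_0+v+\chi(\Theta-s_0-v)$. The averaged equation becomes
\[
\cD v=h+Q(z,v),
\]
with $\cD$ as in Lemma \ref{l:lin}. On $K^+\cap L$ we have $h=0$, and $Q=O(|v|^2)$ is defined for small $v$. On $\{x>0\}$ we have $Q=0$ for \emph{all} $v$, by \eqref{eq:av}.

The set $K^+\cap L$ is accessible in $L$. So Lemma \ref{l:lin} gives $v_N$ with $\cD v_N=h$ on $L$ and $v_N\to0$ uniformly on $K^+\cap L$. With $v=\chi v_N+w$ the equation is
\[
\cD w=Q(z,w)+\big[Q(z,w+\chi v_N)-Q(z,w)-\chi_\zb v_N\big].
\]
The bracket tends to zero uniformly, and $s=s_0+w$ on $K$. Lemma \ref{l:pert}(ii) now gives a solution $s_1$ of the averaged equation on $L$, with the given periods, which is arbitrarily close to $s_0$ on $K$.

\subsection{Oscillation}
For $N\in\mathbb N$ put $G=\chi e^{Nz}$ and $\varpi_N=e^{-4\ii\im G}$, and substitute
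\[
(p,q)=(e^Gp',e^{-G}q').
\]
Since $c_3=0$, the real part of $G$ cancels from the nonlinearity. Thus \eqref{eq:S} becomes the averaged equation for $(p',q')$, with the additional term
\[
e_N=\frac{\ii b}2\Big((\varpi_N-\mathbf 1_{x<0})\,\overline{p'}^{\,2}q',\ -(\bar\varpi_N-\mathbf 1_{x<0})\,\overline{q'}^{\,2}p'\Big)+G_\zb\,(-p',q')
\]
on $\Omega$.

Here $G_\zb\to0$ uniformly, $|\varpi_N|=1$, and $\varpi_N\to1$ for $x<0$. For fixed $x>0$, the function $\varpi_N$ has period $2\pi/N$ in $y$. Its mean is the Bessel value $J_0(4e^{Nx})$, which tends to $0$. Hence $\varpi_N\to\mathbf 1_{x<0}$ weakly.

Balls of $C^{2/3}$ are precompact in $C^0$, so Lemma \ref{l:pert}(ii) applies at $s_1$. It yields solutions of \eqref{eq:S} on $L$ with the given periods, converging to $s_1$ on $K$. \qed

\section{Proof of Lemma \ref{l:ext} for mixed signs}\label{s:sl}

We may assume $c_1c_2>0>c_1c_3$. In case (B) this needs no relabelling.

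\subsection{The Gauss map}
For a complex function $e$ consider the forced equation
\begin{equation}\label{eq:forced}
s_\zb=\cN(s)+\tfrac12es.
\end{equation}
Where $pq\ne0$, put
\[
W=pq,\qquad g=\log(p/q)=\rho+\ii\theta,\qquad R=c_1\cos^2\theta+c_2\sin^2\theta+c_3\sinh^2\rho .
\]
The twist changes $\theta$ by constants which leave $R$ invariant. Equation \eqref{eq:forced} is equivalent to
\[
g_\zb=2\ii R\,\overline W,\qquad W_\zb=-2\ii R_g|W|^2+eW .
\]
We only consider small $|\rho|$, for which $R\ne0$ and
\begin{equation}\label{eq:stable}
-R_\rho/(\rho R)\ge\mathrm{const}>0 .
\end{equation}
Eliminating $W$ gives the equivalent equation
\begin{equation}\label{eq:harm}
\Delta g=4(R_g/R)\,g_zg_\zb+4\bar e\,g_\zb .
\end{equation}

To recover a spinor from $g$, the zeros of $W$ must have even order. We shall prescribe them through $V=|R|^{-1/2}\,\overline{g_\zb}=\mp2\ii|R|^{1/2}W$. Put
\[
\eta_V=2\re(\ii|R|^{1/2}V\,dz),\qquad\eta=\eta_V+\rho_x\,dy-\rho_y\,dx .
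\]
Then \eqref{eq:harm} is equivalent to the first two of the following equations, and implies the third:
\begin{align}
d\theta&=\eta,\label{eq:1}\\
V_\zb&=\Phi V,\qquad\Phi:=e-\frac{\ii}{2R}\,(R_\rho\eta-R_\theta\,d\rho)(\partial_\zb),\label{eq:2}\\
\Delta\rho&=\frac{\langle R_\rho\,d\rho+2R_\theta\,\eta_V,\,d\rho\rangle}{2R}-\frac{R_\rho|\eta|^2}{2\rho R}\,\rho+4|R|^{1/2}\re(eV).\label{eq:3}
\end{align}
Conversely, if $(\rho,\theta,V)$ satisfies \eqref{eq:2} and \eqref{eq:3}, then differentiating $\eta$ gives
\begin{equation}\label{eq:frob}
d\eta=\frac{R_\theta}{2R}\,(d\theta-\eta)\wedge\eta_V .
\end{equation}

\subsection{The inner solution}
We use the configuration of \S\ref{ss:conf}, with a particular $K^+$. Apply Lemma \ref{l:layer} twice to regular neighborhoods of $S$, and then Lemma \ref{l:gp}. We obtain regular neighborhoods $K'\prec K''$ with $|p|>|q|$ on $bK'$ and $|p|<|q|$ on $bK''$. In each annulus between them, the regular level $|p|=|q|$ contains an essential analytic Jordan curve. Let $K^+$ be bounded by these curves. Then $\rho=0$ on $bK^+$.

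Remove from $K^+$ small open discs, disjoint from $L\cup Z$, around the free endpoints of the arcs. Call the result $D$, and declare the new boundary curves free. Then $\Gamma$ is accessible in $D$. On $bK^+$ impose the totally real condition
\[
p=(p_0/\bar q_0)\,\bar q,
\]
where $s_0=(p_0,q_0)$ is the given spinor. This condition implies $\rho=0$.

Let $U=\{-3a/4\le x\le-a/4\}$. Consider continuous functions $e$ supported in $U$ with $|e|\le\epsilon_0$. By Lemma \ref{l:pert}(i) and the implicit function theorem, \eqref{eq:forced} has a solution $s(e)$ on $D$ with this boundary condition and the given periods. It depends continuously on $e$, and $s(0)=s_0$.

Denote its data on $Z_-$ by $g_0=\rho_0+\ii\theta_0$, $V_0$, and $\Phi_0$. Elliptic regularity gives $g_0\in C^{1,2/3}(Z_-)$, continuously in $e$. We take $\epsilon_0=\epsilon_0(a)$ so small that $\|g_0\|_{C^{1,2/3}}$ and $\sup1/|V_0|$ are bounded independently of $a$. Below, constants $C$ do not depend on $a$, $e$, or $N$.

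Let $\cT:L^8(Z)\to W^{1,8}(Z)$ be the restriction of a Cauchy transform on a fixed longer cylinder. By \eqref{eq:2},
\[
V_0=\sigma_0^2\exp\varphi_0,\qquad\varphi_0=\cT(\mathbf 1_{Z_-}\Phi_0),
\]
where $\sigma_0$ is holomorphic, bounded in $C^{2/3}(Z_-)$, and periodic or antiperiodic in $y$. Take $N$ even or odd accordingly. Let $\sigma_{0,N}$ be the Fej\'er mean of $\sigma_0$ with frequencies at most $N/2$ in modulus. It is an exponential polynomial in $z$, bounded by $Ce^{Nx/2}$ for $x\ge0$. Put
\[
\sigma_N=\sigma_{0,N}+\sqrt N\,e^{Nz/2},\qquad\mu=Ne^{Nx}.
\]
For large $N$ we have
\begin{equation}\label{eq:sig}
|\sigma_N|^2\le C(1+\mu)\ \text{ on }Z,\qquad|\sigma_N|^2\ge\mu/2\ \text{ for }x\ge0 .
\end{equation}
Moreover $\sigma_N-\sigma_0\to0$ on compact subsets of $\{x<0\}$, uniformly in $e$.

\subsection{A fixed point problem}
We seek a solution $g$ of \eqref{eq:harm} on $Z$ with $V=\sigma_N^2\exp\varphi$, and we glue it to $g_0$. Let $\chi(x)$ pass from $0$ to $1$ inside $U$. Put $\delta=g-g_0$ and $\tilde g=g_0+\chi\delta$. If $g$ and $g_0$ solve \eqref{eq:harm} with the same $e$, then
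\[
\Delta\tilde g-4(R_g/R)(\tilde g)\,\tilde g_z\tilde g_\zb=4\bar e\,(\partial_\zb g_0+\chi\delta_\zb)+E .
\]
Here $E$ is a smooth function of $(z,g_0,dg_0,\delta,d\delta)$, which vanishes off $U$ and when $(\delta,d\delta)=0$. So $\tilde g$ solves the unforced equation if and only if
\begin{equation}\label{eq:match}
e=\mathcal E(\delta,d\delta),
\end{equation}
for a function $\mathcal E$ of the same kind. It is defined, and bounded by $\epsilon_0$, when $|\delta|+|d\delta|\le\epsilon_1$, for some $\epsilon_1>0$ independent of $N$.

Let $\mathcal C$ be the closed convex set of triples $(e,\rho,\varphi)\in C^0\times C^1(Z)\times C^{2/3}(Z)$, with $e$ as above, such that
\begin{equation}\label{eq:set}
\|\varphi\|_{C^{2/3}}\le1,\qquad|\rho|\le C_*a,\qquad\mu|\rho|+|d\rho|\le C_*\exp(-\tfrac12\epsilon e^{Nx}).
\end{equation}
The constants will be chosen in the order $\epsilon,C_*,a,\epsilon_0,\epsilon_1,N$, with $C_*^2a\le1$.

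A triple determines $V=\sigma_N^2\exp\varphi$. It also determines $\theta$, through the ordinary differential equation $\theta_x=\eta(\partial_x)$ with $\theta=\theta_0$ at $x=-a$. We define a new triple as follows.
\begin{itemize}
\item $\varphi'=\cT\Phi$.
\item Write \eqref{eq:3} as $\Delta\rho=\langle B,d\rho\rangle+P\rho+h$, term by term. Let $\rho'$ solve the linear equation
\[
\mathcal L\rho':=\Delta\rho'-\langle B,d\rho'\rangle-P\rho'=h,
\]
with $\rho'=0$ at $x=x_1$ and $\rho'_x=\partial_y\theta_0-\eta_V(\partial_y)$ at $x=-a$. This problem is uniquely solvable because $P\ge0$.
\item Compute $\theta'$ and $\eta'$ from $(e,\rho',\varphi')$. On $U$ form the pair
\[
(\rho'+\ii\theta'-g_0,\ \ d\rho'+\ii\eta'-dg_0).
\]
If its supremum norm exceeds $\epsilon_1$, rescale it to norm $\epsilon_1$. Let $e'$ be the value of $\mathcal E$ on the result.
\end{itemize}

We claim that this maps $\mathcal C$ into itself. By \eqref{eq:stable}, \eqref{eq:sig}, and $C_*^2a\le1$, for large $N$ we have
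\[
|B|\le C_1(1+\mu),\qquad0\le P\le C_1(1+\mu+C_*)^2,\qquad P\ge\mu^2/C_1\ \text{ for }x\ge0 .
\]
The Neumann data have $C^{2/3}$ norm at most $C_1$, and $h$ is supported in $U$ with $|h|\le1$. Here $C_1\ge1$ does not depend on $C_*$.

Define a positive decreasing $C^{1,1}$ function $\psi(x)$ by
\[
\psi=\frac{C_2}N\exp(\epsilon-\epsilon e^{Nx})\ \ (x\ge0),\qquad\psi'=-\epsilon C_2\exp\big(2C_1(x+e^{Nx}-1)\big)\ \ (x\le0).
\]
For $x\ge0$ we have $\mathcal L\psi\le(\epsilon^2+2C_1\epsilon-1/C_1)\mu^2\psi\le0$ if $\epsilon$ is small. For $x\le0$ we have $\mathcal L\psi\le C_1(1+\mu)\psi'$, and $\psi'<-C_1$ if $C_2$ is large. The maximum principle gives $|\rho'|\le\psi$. In particular,
\begin{equation}\label{eq:pin}
|\rho'|\le C(|x|+1/N)\quad\text{on }Z_- .
\end{equation}

Now apply the interior and boundary gradient estimates on discs of radius $|x|/2+1/N$ for $x\le0$, and of radius $1/\mu$ for $x\ge0$. On these discs the rescaled coefficients are bounded independently of $C_*$. We get $|d\rho'|\le C$ for $x\le0$ and $|d\rho'|\le C\mu\psi$ for $x\ge0$. So $\rho'$ satisfies \eqref{eq:set} for a suitable $C_*$. We fix it, and let $C$ depend on it from now on.

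By \eqref{eq:set}, $|\Phi|\le C\exp(-\frac12\epsilon e^{Nx})$. Hence $\|\varphi'\|_{C^{2/3}}\le C(a+1/N)^{1/8}\le1$ for small $a$ and large $N$. This proves the claim.

For fixed $N$ the map is continuous, and it is compact because each component gains H\"older regularity. Schauder's theorem gives a fixed point. By bootstrapping it satisfies \eqref{eq:2} and \eqref{eq:3} classically.

By construction $d\theta-\eta=u\,dy$, and the Neumann condition says that $u=0$ at $x=-a$. Equation \eqref{eq:frob} is a linear homogeneous differential equation for $u$ in $x$. So $u=0$, and $g=\rho+\ii\theta$ solves \eqref{eq:harm} on $Z$.

\subsection{The limit $N\to\infty$}
We show that $\delta\to0$ in $C^1(U)$. Along a subsequence, $e$ converges weakly, $g_0$ converges in $C^1(Z_-)$, $\varphi$ converges in $C^{2/3}$, and $g$ converges in $C^1$ on compact subsets of $\{-a\le x<0\}$.

The limit $g$ has bounded gradient. It solves \eqref{eq:1}--\eqref{eq:3} on $Z_-$ with
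\[
V=\sigma_0^2\exp\varphi,\qquad\varphi=\cT(\mathbf 1_{Z_-}\Phi).
\]
It has $\theta=\theta_0$ at $x=-a$, and $\rho=0$ at $x=0$ by \eqref{eq:pin}. The limit of $g_0$ satisfies the same conditions.

For these limits put $\mathsf d=\sup_{Z_-}(|\delta|+|d\delta|)$. Then
\[
|\delta|\le2a\,\mathsf d,\qquad|\Delta\delta|\le C\mathsf d,\qquad\|\varphi-\varphi_0\|_{C^{2/3}}\le Ca^{1/8}\mathsf d .
\]
Since $R$ is even in $\rho$ and $\rho,\rho_0=O(a)$, the Neumann data of $\re\delta$ at $x=-a$ have $C^{2/3}$ norm at most $Ca^{1/8}\mathsf d$. The gradient estimate for the mixed problem on a collar of width $a$ gives $|d\re\delta|\le Ca^{1/8}\mathsf d$. By \eqref{eq:1} the same bound holds for $d\im\delta$. Hence $\mathsf d\le Ca^{1/8}\mathsf d$, and $\mathsf d=0$ if $a$ was chosen small enough.

So for large $N$ no rescaling occurs in the definition of $e'$. Then \eqref{eq:match} holds and $e\to0$.

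The map $\tilde g$ equals $g_0$ on the inner side of $U$ and $g$ on the outer side. Its function $W$ has no zeros on $U$, and beyond $U$ it is $\sigma_N^2$ times a nonvanishing function. Therefore $\sqrt W\,(e^{\tilde g/2},e^{-\tilde g/2})$ continues $s(e)$ to a solution of \eqref{eq:S} on $D\cup Z\supset L$. It has the given twist and periods, and it converges to $s_0$ on $K$. \qed

\section{Completion of the proof: equal signs}\label{s:comp}

In case (B) equal signs are positive. In case (A) we reverse the orientation if necessary. So we assume that all $c_j>0$.

\subsection{The spectral curve}
Let $\Sigma\subset\mathbb{CP}^3$ be the closure of the curve
\[
u_1^2-m_1^2=u_2^2-m_2^2=u_3^2-m_3^2=:t .
\]
Since $c_j>0$, an equality $m_i^2=m_j^2$ with $i\ne j$ forces $m_i=m_j>0$. If the $m_j$ are distinct, $\Sigma$ is a smooth elliptic curve. If exactly two are equal, it consists of two conics meeting in two nodes. If all are equal, it consists of four lines through $u=0$. At singular points $t\ne0$.

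The group $\mathsf V$ of diagonal matrices in $\mathrm{SO}_3$ acts on $\Sigma$, transitively on its components. Near the point $P_\infty$ at infinity in the direction $(1,1,1)$ we use the coordinate $\lambda$ with $u_j=\lambda^{-1}\sqrt{1+m_j^2\lambda^2}$.

Let $(i,j,k)$ range over the permutations of $(1,2,3)$, and put $\Pi=m_1m_2m_3$. Define $v$ by
\begin{equation}\label{eq:v}
t\,v_i=m_jm_ku_i+m_iu_ju_k .
\end{equation}
Substitution gives
\begin{gather}
u_jv_k=m_ku_i+m_jv_i,\label{eq:uv}\\
t^2(v_i^2-m_i^2)=2\Pi(\Pi+u_1u_2u_3)+t\,(m_1^2m_2^2+m_2^2m_3^2+m_3^2m_1^2).\notag
\end{gather}
So $v\in\Sigma$. It is nonconstant, since $v_i=m_i+m_jm_k\lambda+O(\lambda^2)$.

The relations \eqref{eq:uv} are symmetric in $u$ and $v$, and they imply \eqref{eq:v}. Hence $u\mapsto v$ is a birational involution. It is regular at the singular points, so it is an automorphism of $\Sigma$. It commutes with $\mathsf V$, and the poles of $v$ form the orbit of $(m_1,m_2,m_3)$. Let $\varsigma(u)=\bar v$, an antiholomorphic involution.

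At the smooth point $O$ given by $u_i=\sqrt{c_jc_k}$ we have $u_1u_2u_3=c_1c_2c_3>\Pi$. So $v$ is finite there, and \eqref{eq:uv} determines it uniquely. Since $v=u$ is a solution, $\varsigma$ fixes $O$, and hence an arc through $O$.

Identify $(\C^3,\times)$ with $\mathfrak{sl}_2(\C)$, so that $\R^3=\mathfrak{su}_2$ and $e_3$ is diagonal. Put
\[
\mathsf L(A)=\sum_j(u_jA_j+v_j\bar A_j)\,e_j .
\]
By \eqref{eq:uv}, the first equation in \eqref{eq:A} implies that the form $\mathsf L(A\,dz)$ is flat. The converse follows by taking the residue at $P_\infty$. This is Cherednik's Lax pair \cite{Ch}.

\subsection{The Iwasawa decomposition}
Let $\Delta$ be a small disc $\{|\lambda|<r\}$. Let $\Sigma'$ be $\Sigma$ minus the eight images of $\Delta$ under $\mathsf V$ and $\varsigma$. Let $\cG$ be the connected Banach Lie group of loops $b\Delta\to\mathrm{SL}_2(\C)$ with absolutely convergent Fourier series. Let $\cG_+$ consist of the loops which extend holomorphically to $\Delta$. Denote their Lie algebras by $\fg$ and $\fg_+$.

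Let $\fk\subset\fg$ be the closed real subalgebra of loops $Y$ which extend holomorphically to $\Sigma'$ with
\[
Y(\gamma u)=\gamma Y(u)\quad(\gamma\in\mathsf V),\qquad Y(\varsigma u)=\overline{Y(u)} .
\]
Define the subgroup $\cK\subset\cG$ in the same way, with $\mathsf V$ acting by conjugation and with $\Psi\circ\varsigma=(\Psi^*)^{-1}$.

\begin{lemma}\label{l:iwa}
We have $\fg=\fk\oplus\fg_+$ and $\fk\cap\lambda^{-1}\fg_+=\mathsf L(\C^3)$. Every $\Phi\in\cG$ factors as $\Phi=\Psi B$ with $\Psi\in\cK$ and $B\in\cG_+$. The factors are unique up to sign and locally smooth in $\Phi$. The group $T$ normalizes $\cK$.
\end{lemma}

\begin{proof}
The group $\mathsf V$ acts trivially on $H^0(\Sigma,\mathcal O)$. It also acts trivially on $H^1(\Sigma,\mathcal O)$, which is dual to the span of $dt/(u_1u_2u_3)$. It has no invariant vector in $\C^3$. So the equivariant $\C^3$-valued Cousin problem is uniquely solvable.

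Spread a loop to the eight circles by the symmetries and solve this problem. Uniqueness gives the reality condition, so $\fg=\fk\oplus\fg_+$. The second identity follows, since $\mathsf L(A)\in\fk$ has residue $A$.

For $\Phi\in\cG$ consider the map
\[
\fk\times\fg_+\to\fg,\qquad(Y,Y_+)\mapsto Y+\Phi Y_+\Phi^{-1}.
\]
Use the splitting of $\fg$ into negative and nonnegative frequencies. Modulo compact operators the map is triangular, with an isomorphism and a Toeplitz operator with invertible symbol on the diagonal. So it is Fredholm, and its index is $0$ because $\cG$ is connected. We show that it is injective.

Let $Y\in\fk\cap\Phi\fg_+\Phi^{-1}$. Then $Y\cdot Y$ extends holomorphically to $\Sigma$, so it is a constant $c$. On the fixed arc of $\varsigma$ the vector $Y$ is real. Hence $c\ge0$, and $c=0$ forces $Y=0$.

Suppose $c>0$. Then $n=\re Y/|\re Y|$ maps $\Sigma'$ to $\mathbb S^2$. Extend it continuously over $\Delta$, and over the other discs by symmetry. The resulting map $n:\Sigma\to\mathbb S^2$ is $\mathsf V$-equivariant and satisfies $n\circ\varsigma=n$. So it has degree $0$ on the component through $O$. We reach a contradiction in each case.
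\begin{itemize}
\item If $\Sigma$ is smooth, $\mathsf V$ acts freely. The flat bundle $(\Sigma\times\R^3)/\mathsf V$ over the quotient torus has $w_2\ne0$. So the plane bundle orthogonal to $n$ has odd Euler number. Its pullback is $n^*T\mathbb S^2$, whence $\deg n\ne0$.
\item Suppose $\Sigma$ has two nodes, say $m_1=m_2$. By equivariance $n$ sends the nodes to $e_3$ and $-e_3$, in some order. On each conic it intertwines the half turn fixing the nodes with the half turn about $e_3$. Such a map has odd degree.
\item If $\Sigma$ consists of four lines, $n(0)$ is fixed by $\mathsf V$, which is impossible.
\end{itemize}

Thus $(Y,Y_+)\mapsto e^Y\Phi e^{Y_+}$ is a local diffeomorphism at $0$. All double cosets $\cK\Phi\cG_+$ are therefore open, and there is only one. An element of $\cK\cap\cG_+$ is holomorphic on $\Sigma$, hence constant, hence $\pm1$ by equivariance.

Finally, let $h\in T$ in case (B). Conjugate $\Psi\in\cK$ by $h$ on the conic $u_1=u_2$, and by $h^{-1}$ on the other conic. The values at the nodes are diagonal and do not change, and the symmetries persist. So $h\Psi h^{-1}\in\cK$.
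\end{proof}

\subsection{Potentials}
Let $\alpha=\mathsf L(A\,dz)$ belong to the given immersion, on a thin open neighborhood $\mathcal U$ of $K$. Its $(0,1)$-part is holomorphic in $\lambda$ on a disc $\Delta'\Supset\Delta$. Together with the twist, it defines a holomorphic $\mathrm{SL}_2(\C)$-bundle on the Stein surface $\mathcal U\times\Delta'$. This bundle is trivial by Grauert's Oka principle \cite[Sec.\ 5.3]{Fo}.

Hence there is a $\cG_+$-valued map $B$, which changes by $B\mapsto hB$ under the twist, such that
\[
\xi=B^{-1}\alpha B+B^{-1}dB
\]
has type $(1,0)$. The form $\xi$ is single valued and flat, hence holomorphic. It has a simple pole at $\lambda=0$ with nonzero nilpotent residue.

Holomorphic line bundles on $\mathcal U$ are trivial, and every homotopy class of maps $K\to\C^*$ contains a map holomorphic near $L$. So after a further holomorphic gauge, independent of $\lambda$, we have
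\[
\xi=\lambda^{-1}\mathsf n\,\omega_0+\xi_+ .
\]
Here $\mathsf n\neq0$ is a constant nilpotent matrix, $\omega_0$ is a nowhere vanishing holomorphic $1$-form near $L$, and $\xi_+$ is a $\fg_+$-valued holomorphic $1$-form near $K$.

Conversely, replace $\xi_+$ by any $\fg_+$-valued holomorphic form $\xi'_+$ near $L$, and call the result $\xi'$. Solve $d\Phi=\Phi\xi'$ on the universal cover, with $\Phi=B$ at a vertex, and factor $\Phi=\Psi'B'$. By Lemma \ref{l:iwa},
\[
\Psi'^{-1}d\Psi'=B'\xi'B'^{-1}-dB'\,B'^{-1}=\mathsf L(A'dz),
\]
where $A'$ is null and nowhere zero. So $A'$ solves \eqref{eq:A}. If $\pi_+$ is the projection to $\fg_+$ along $\fk$, then
\begin{equation}\label{eq:B}
dB'\,B'^{-1}=\pi_+(B'\xi'B'^{-1}).
\end{equation}

On each edge of a spine $\Gamma$ of $K$, solve \eqref{eq:B} with $B'=B$ at the initial vertex. We impose two conditions:
\begin{enumerate}
\item[(I)] $B'=B$ at the final vertex;
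\item[(II)] the period of $A'$ in $I$ equals that of $A$.
\end{enumerate}
If (I) holds on all edges, the monodromy of $\Phi$ along a loop with twist $h$ lies in $\cK h$. Since $h$ normalizes $\cK$, the factor $B'$ changes to $\pm hB'$. So if $\xi_+'$ is close to $\xi_+$ on $K$, then $A'$ has a spinor with the given twist, close to the given spinor on $K$. By (II) this spinor defines the required $H$-map on $L$.

It remains to solve (I) and (II). These equations depend smoothly on $\xi_+'|_\Gamma$ in the $C^0$ norm, and they hold for $\xi_+$. We use two kinds of variations on each edge.

First take $\delta\xi_+=Y\beta_0$, with $Y\in\fg_+$ and $\beta_0$ a real $1$-form of integral $1$ concentrated near a point. By variation of constants in \eqref{eq:B}, the change of the final value of $B'$ is $\int\mathcal S\,Y\beta_0$, where $\mathcal S$ is a norm continuous family of invertible operators. This is an invertible function of $Y$ when the support of $\beta_0$ is small.

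Next let $k$ be an $\mathrm{SL}_2(\C)$-valued function on the edge, independent of $\lambda$ and equal to $1$ near the ends. Replace $(A,B)$ by $(kAk^{-1},kB)$ in the formula for $\xi$. This preserves the residue and condition (I), and it realizes arbitrary small variations of $s$ inside the edge. Since the edge has a good point, finitely many such variations span all directions in (II).

So the linearization of (I) and (II) is triangular and invertible on a parameter space $(\fg_+\times\R^{\dim I})^n$, whose definition involves only finitely many forms on $\Gamma$. By Mergelyan's theorem we may replace these by forms holomorphic near $L$, and the linearization stays invertible.

By Runge's theorem for Banach space valued forms, $\xi_+$ can be approximated on $K$ by forms holomorphic near $L$. The implicit function theorem corrects each sufficiently close approximant, by a small parameter, to a solution of (I) and (II). This completes the proof of Lemma \ref{l:ext}, and with it the proof of Theorem \ref{th:main}. \qed

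\end{document}
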